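\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Main}{Theorem}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{definition}
\newtheorem{define}[theo]{Definition}
\newtheorem{remark}[theo]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\bh}{\mathbf h}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\mes}{mes}

\title{Gallagher's theorem on curves and manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

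\begin{document}

\begin{abstract}
We study the products $\|q\alpha_1\|\cdots\|q\alpha_n\|$ for a typical point
$\alpha$ of a submanifold of $\R^n$. We prove the divergence part of
Gallagher's theorem on every nondegenerate manifold, in its simultaneous and
dual forms and with arbitrary inhomogeneous shifts. The method does not use
curvature. It also gives $\liminf q(\ln q)^n\prod_i\|q\alpha_i\|=0$ at almost
every point of every rectifiable curve. The proof treats the solutions as rare
visits of a Cartan orbit to the cusp, and conditions on short leaves of one
Lyapunov foliation.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Multiplicative approximation on manifolds}
Let $n\geq2$, let $\psi:\N\to[0,\infty)$ be non-increasing, and let $\|\cdot\|$
be the distance to the nearest integer. For $\theta\in\R^n$ and
$\vartheta\in\R$ consider the sets
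\begin{align*}
\cS(\psi,\theta)&=\Big\{\alpha\in\R^n:\prod_{i=1}^n\|q\alpha_i-\theta_i\|<\psi(q)
\text{ for infinitely many }q\in\N\Big\},\\
\cD(\psi,\vartheta)&=\Big\{\alpha\in\R^n:\|\bh\cdot\alpha-\vartheta\|<\psi(\Pi(\bh))
\text{ for infinitely many }\bh\in\Z^n\Big\},
\end{align*}
where $\Pi(\bh)=\prod_i\max(1,|h_i|)$. They describe the \emph{simultaneous} and
the \emph{dual} problems of multiplicative approximation. Littlewood's
conjecture says that $\cS(\varepsilon/q,0)$ is the whole space for each
$\varepsilon>0$. For typical $\alpha$ much more is true, and the relevant
condition is
\begin{equation}\label{div}
\sum_{q=1}^\infty\psi(q)(\ln q)^{n-1}=\infty .
\end{equation}

\medskip
\noindent{\bf Theorem \cite{Ga}.} {\it The set $\cS(\psi,0)$ has full Lebesgue
measure if \eqref{div} holds, and measure zero otherwise.}
\medskip

This says nothing about the points of a proper submanifold $\cM\subset\R^n$.
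Recall that $\cM$ is \emph{nondegenerate} if near almost every point it has,
for some $l$, a $C^l$ parametrization whose partial derivatives of orders
$1,\dots,l$ at that point span $\R^n$. Kleinbock and Margulis \cite{KM} proved
the conjectures of Baker and Sprind\v zuk by showing that $\cS(\psi,0)$ and
$\cD(\psi,0)$ are null on such manifolds when $\psi(q)=q^{-1-\varepsilon}$.
Their work left the problem of finding the exact condition on $\psi$; see
\cite{BKM,BV}. For ordinary, non-multiplicative, approximation the
corresponding problem is treated in \cite{BKM,BBKM,Be,BY}.

In the multiplicative problem the convergence side is the better understood.
If \eqref{div} fails, then $\cD(\psi,0)$ is null on every nondegenerate
manifold, by a theorem of Bernik, Kleinbock and Margulis \cite{BKM}. For
$\cS(\psi,0)$ see \cite{BL} for plane curves and the recent preprint
\cite{CSTY} for smooth nondegenerate manifolds.

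On the divergence side, the results known to us concern special manifolds.
Lines parallel to a coordinate axis were treated by Beresnevich, Haynes and
Velani \cite{BHV}, Chow \cite{Ch}, and Chow and Technau \cite{CT}; see also
\cite{LTZ}. Chow and Yang \cite{CY} proved that
$\liminf q(\ln q)^2\|q\alpha_1\|\|q\alpha_2\|=0$ almost everywhere on any line
in the plane. Chow and Yu \cite{CYu} treated classes of hypersurfaces of large
dimension by Fourier analysis.

We settle the divergence case for all nondegenerate manifolds.

\begin{Main}\label{ThMan}
Let $\cM\subset\R^n$ be a nondegenerate manifold of any positive dimension, and
suppose that \eqref{div} holds. Then for every $\theta\in\R^n$ and
$\vartheta\in\R$, almost every point of $\cM$ belongs to
$\cS(\psi,\theta)\cap\cD(\psi,\vartheta)$.
\end{Main}

For the curve $(x,x^2,\dots,x^n)$, Theorem \ref{ThMan} and \cite{BKM} give the
exact form of Baker's conjecture. The inequality
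$$|a_nx^n+\dots+a_1x+a_0|<\psi\big(\Pi(a_1,\dots,a_n)\big)$$
has infinitely many integer solutions for almost all $x$ if \eqref{div} holds,
and for almost no $x$ otherwise.

Nondegeneracy serves only to exclude Liouville points, in the following sense.

\begin{define}\label{DefDio}
Let $w\in\N$ and $\vartheta\in\R$. A point $\alpha\in\R^n$ is
\emph{$w$-Diophantine over $\vartheta$} if
$\|\bh\cdot\alpha+b\vartheta\|\geq H^{-w}$ for all integers $H\geq2$ and all
$\bh\in\Z^n\setminus\{0\}$, $b\in\Z$ with $\max_i|h_i|\leq H$ and $|b|\leq H$.
It is \emph{Diophantine over $\vartheta$} if this holds for some $w$.
\end{define}

\begin{Main}\label{ThGraph}
Let $f:\R\to\R^{n-1}$ be Lipschitz, let $\theta\in\R^n$, and suppose that
\eqref{div} holds. Then for almost every $x$ such that $(x,f(x))$ is
Diophantine over $\theta_1$, we have
$(x,f(x))\in\cS(\psi,\theta)\cap\cD(\psi,\theta_1)$.
\end{Main}

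For constant $f$ this should be compared with \cite{CT}. That paper allows all
shifts, but for $n\geq3$ it needs a specific bound on the multiplicative
exponent of the constant. We allow any finite exponent, but exclude some
shifts.

In the homogeneous problem, a mild lower bound on $\psi$ lets us drop all
arithmetic assumptions.

\begin{Main}\label{ThRect}
Suppose that \eqref{div} holds and that $\psi(q)\geq q^{-1-1/n}$ for large $q$.
Then the complement of $\cS(\psi,0)\cap\cD(\psi,0)$ meets every rectifiable
curve in a set of zero length. In particular, at almost every point of every
rectifiable curve in $\R^n$,
$$\liminf_{q\to\infty}\;q\,(\ln q)^n(\ln\ln q)\,\|q\alpha_1\|\cdots\|q\alpha_n\|=0 .$$
\end{Main}

Thus the set where the last relation fails is purely unrectifiable, although
it has Hausdorff dimension $n$ by \cite{Ba,FK}.

\subsection{Plan of the paper}
Our starting point is the method by which Dolgopyat and Fayad \cite{DF} proved
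a Poisson law for multiplicative small denominators. A solution with
$q\approx Q$ and $\|q\alpha_i\|\approx Q^{-\tau_i}$ is a visit to the cusp by an
orbit of the Cartan action on the space of lattices. The time of the visit is
determined by $Q$ and $\tau$. In \cite{DF} these rare visits are controlled by
first and second moments, and successive visits are decoupled by conditioning
on shorter and shorter leaves of a single Lyapunov foliation. The leaves are
shown to equidistribute outside a set of small Haar measure. This is not enough
for a lattice that varies along a curve.

We keep only the times for which $\tau_2,\dots,\tau_n$ are small. They fill a
thin open cone, which carries a fixed proportion of the series \eqref{div}.
A cone of this kind was used for lines in \cite{CY}. For such times a solution
depends on $\alpha_1$ at a scale close to $Q^{-2}$, but on the other coordinates
only at a scale close to $Q^{-1}$. Hence an arc of a Lipschitz graph that is
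slightly shorter than $Q^{-1}$ may be replaced by a horizontal segment, that
is, by a Lyapunov leaf. We show that this leaf equidistributes as soon as it
passes through a Diophantine point. The whole argument can be written in terms
of Farey intervals, and we present it in that form.

Section \ref{SPrel} collects elementary facts. In Section \ref{SRed} a
martingale argument reduces Theorem \ref{ThGraph} to a lower bound for a
conditional probability (Theorem \ref{ThCond}). In Section \ref{SEq} we cut a
leaf into Farey intervals. Renormalization turns each of them into a line, and
we prove that these lines are equidistributed with a power saving. Section
\ref{SModel} contains the moment estimates for the solutions on a random line.
The two ingredients are combined in Section \ref{SProof}. Theorems \ref{ThMan}
and \ref{ThRect} are deduced in Section \ref{SMan}. An exponential sum over
$SL_2(\Z)$ is estimated in the appendix.

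\section{Preliminaries}\label{SPrel}

\subsection{Notation}
We put $d=n-1$, $\T=\R/\Z$ and $e(z)=e^{2\pi iz}$. For vectors, $|\cdot|$ is the
supremum norm and $\|\cdot\|$ is the distance to the integer lattice in this
norm. Lebesgue measure is denoted by $\mes$. In the proof of Theorem
\ref{ThGraph}, implied constants and the meaning of ``large'' depend only on
$n$, on the exponent $w$, on the Lipschitz constant of $f$, and on cutoff
functions that are fixed once and for all.

\subsection{Rare events}
If $N\geq0$ is a random variable with $0<\E N^2<\infty$, the Cauchy--Schwarz
inequality gives
\begin{equation}\label{PZ}
\mathbb P(N>0)\geq(\E N)^2/\E N^2 .
\end{equation}
We also use L\'evy's form of the Borel--Cantelli lemma \cite[\S4.3]{Du}.

\begin{lemma}\label{LmLevy}
Let $(\cF_i)$ be an increasing sequence of $\sigma$-algebras and let
$A_i\in\cF_{i+1}$. Then almost every point at which
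$\sum_i\mathbb P(A_i|\cF_i)=\infty$ belongs to infinitely many $A_i$.
\end{lemma}

\subsection{Farey intervals}
A \emph{Farey interval} is an interval $(p_1/q_1,p_2/q_2)$ with $p_i\in\Z$,
$q_i\in\N$ and $p_2q_1-p_1q_2=1$. Its length is $1/(q_1q_2)$. We parametrize it
by
\begin{equation}\label{param}
x(u)=\frac{p_1+up_2}{q_1+uq_2},\quad u>0,\qquad\text{so that}\quad
x'(u)=\frac1{(q_1+uq_2)^2}.
\end{equation}

\begin{lemma}\label{LmRen}
Let $\zeta\in\R$ and $\lambda\in\Z^2+\zeta(-q_2,q_1)$. Then
$q=\lambda_1q_1+\lambda_2q_2$ is an integer, and
$$\|q\,x(u)-\zeta\|\leq\frac{|\lambda_1u-\lambda_2|}{q_1+uq_2}.$$
\end{lemma}

\begin{proof}
The terms containing $\zeta$ cancel in $q$, while
$\lambda_1p_1+\lambda_2p_2\in\Z+\zeta$. So $qx-\zeta$ is congruent modulo $1$ to
$\lambda_1(q_1x-p_1)+\lambda_2(q_2x-p_2)$. For $x=x(u)$ the two brackets equal
$u/(q_1+uq_2)$ and $-1/(q_1+uq_2)$.
\end{proof}

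\subsection{Overlaps}
The following estimate is classical.

\begin{lemma}\label{LmOver}
Let $a,b\in\N$ be coprime, let $\varphi,\varphi'\in\R$ and $\omega,\omega'>0$, and
put $\Omega=b\omega+a\omega'$. The set of $z\in\T$ with
$\|az+\varphi\|\leq\omega$ and $\|bz+\varphi'\|\leq\omega'$ has measure at most
\begin{equation}\label{over}
2\min\Big(\frac\omega a,\frac{\omega'}b\Big)\,
\#\{\nu\in\Z:|b\varphi-a\varphi'-\nu|\leq\Omega\}.
\end{equation}
Moreover $\min(\omega/a,\omega'/b)\,\Omega\leq2\omega\omega'$, so that \eqref{over}
is at most $8\omega\omega'+2\omega/a$.
\end{lemma}

\begin{proof}
Suppose that $|az+\varphi-i|\leq\omega$ and $|bz+\varphi'-i'|\leq\omega'$ with
$i,i'\in\Z$. Then $\nu=bi-ai'$ is counted in \eqref{over}. It determines
$(i,i')$ up to a multiple of $(a,b)$, that is, up to an integer translation of
$z$. The pair $(i,i')$ confines $z$ to an interval of length
$2\min(\omega/a,\omega'/b)$. For the last assertion, note that there are at most
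$1+2\Omega$ values of $\nu$.
\end{proof}

\section{Reduction to a conditional estimate}\label{SRed}

\subsection{The partitions}
Write $\alpha(x)=(x,f(x))$ and $\vartheta=\theta_1$. By periodicity it suffices
to consider $x\in(0,1)$. Fix $w\in\N$, and let $K$ be the set of $x\in(0,1)$ for
which $\alpha(x)$ is $w$-Diophantine over $\vartheta$. It is enough to prove
Theorem \ref{ThGraph} for almost every $x\in K$. Put
$$\sigma=\frac1{10w},\qquad\kappa=\frac\sigma{9n},\qquad\eta=\frac\kappa{10}.$$
To a large integer $M$ we associate
\begin{equation}\label{DefS}
Q=2^M,\qquad L=\lfloor\eta M\rfloor,\qquad
S_M=L^d\sum_{j=L}^{2L}2^{M+j-n}\,\psi\big(2^{M+j+n+7}\big).
\end{equation}

Given an irrational $x\in(0,1)$, stop its continued fraction at the first
convergent whose denominator $r$ is at least $Q^{1/2+\sigma}$. The numbers whose
expansion starts in the same way form, up to endpoints, a Farey interval $J$
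with both denominators in $[r,2r]$. We write $r=r(J)$. These intervals form a
partition $\cP_M$ of $(0,1)$ modulo a countable set, and $\cP_{M'}$ refines
$\cP_M$ for $M'>M$. Also
\begin{equation}\label{length}
\mes J\leq r^{-2}\leq Q^{-1-2\sigma}.
\end{equation}

\begin{define}
An interval $J\in\cP_M$ is \emph{good} if it meets $K$ and
$r(J)\leq Q^{1/2+2\sigma}$.
\end{define}

Let $E_M$ be the set of $x\in(0,1)$ for which there is an integer $q\in[Q,Q^2]$
with
$$\psi(q)\geq Q^{-2},\qquad\prod_{i=1}^n\|q\alpha_i(x)-\theta_i\|\leq\tfrac12\psi(q).$$
Let $E_M^*$ be the set of $x\in(0,1)$ for which there is $\bh\in\Z^n$ with
$\Pi(\bh)\in[Q,Q^2]$ and
$$\psi(\Pi(\bh))\geq Q^{-2},\qquad
\|\bh\cdot\alpha(x)-\vartheta\|\leq\tfrac12\psi(\Pi(\bh)).$$

\begin{theo}\label{ThCond}
There is $c>0$ such that for all large $M$, all good $J\in\cP_M$, and
$E\in\{E_M,E_M^*\}$,
$$\mes(E\cap J)\geq\big(c\min(1,S_M)-M^{-1}\big)\mes J .$$
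\end{theo}

This is proved in Sections \ref{SEq}--\ref{SProof}.

\subsection{Proof that Theorem \ref{ThCond} implies Theorem \ref{ThGraph}}
By \eqref{div} and monotonicity, the series $\sum_\nu\nu^d2^\nu\psi(2^\nu)$
diverges. The number $S_M$ is comparable to the part of this series with
$$M+L\leq\nu-n-7\leq M+2L .$$
Since $(1+\eta)(1+\eta/2)<1+2\eta$, these ranges cover all large $\nu$ when $M$
runs over the numbers $\lceil(1+\eta/2)^i\rceil$. Restrict $i$ to a suitable
residue class to a large fixed modulus. We obtain a sequence of large integers
$M_i$ with
$$M_{i+1}\geq10M_i,\qquad\sum_i\min(1,S_{M_i})=\infty .$$

Let $Q_i=2^{M_i}$, let $\cF_i$ be generated by $\cP_{M_i}$, and let $A_i$ be the
union of the elements of $\cP_{M_{i+1}}$ that meet $E_{M_i}$. For almost every
$x$, consecutive convergent denominators $r'<r$ eventually satisfy
$r\leq(r')^{1+\sigma}$. As $(\frac12+\sigma)(1+\sigma)\leq\frac12+2\sigma$, almost
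every $x\in K$ lies in a good element of $\cP_{M_i}$ for all large $i$. By
Theorem \ref{ThCond}, $\sum_i\mathbb P(A_i|\cF_i)=\infty$ at such points. By
Lemma \ref{LmLevy}, almost every $x\in K$ lies in infinitely many $A_i$.

If $x\in A_i$, then \eqref{length} shows that $x$ is within $Q_i^{-10}$ of a point
$x'\in E_{M_i}$. Let $q\in[Q_i,Q_i^2]$ be an integer attached to $x'$ by the
definition of $E_{M_i}$. Passing from $x'$ to $x$ changes the product by
$O(Q_i^{-8})$, which is less than $\psi(q)/2$. So $q$ is a solution for
$\alpha(x)$. Hence $\alpha(x)\in\cS(\psi,\theta)$ for almost all $x\in K$. Since
$|\bh|\leq\Pi(\bh)$, the same argument with $E_M^*$ gives
$\alpha(x)\in\cD(\psi,\vartheta)$. \qed

\section{Rate of equidistribution along a leaf}\label{SEq}

\subsection{Farey subintervals}\label{SSSub}
Fix a good interval $J=(a_1/r_1,a_2/r_2)\in\cP_M$ and a point $x_0\in J\cap K$.
Put
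$$y=f(x_0),\qquad r=r(J),\qquad R=Q/r .$$
We identify $\Gamma=SL_2(\Z)$ with the set of $\gamma\in\Z^4$ such that
$\gamma_1\gamma_4-\gamma_2\gamma_3=1$. Fix a smooth function $W:\R^4\to[0,1]$ that
is supported in $(\frac12,5)^4$ and equals $1$ on $[1,4]^4$. For $\gamma\in\Gamma$
with $W(\gamma/R)>0$ let
$$(p_1,q_1)=\gamma_1(a_1,r_1)+\gamma_2(a_2,r_2),\qquad
(p_2,q_2)=\gamma_3(a_1,r_1)+\gamma_4(a_2,r_2).$$
These vectors define a Farey interval $J_\gamma\subset J$ with
\begin{equation}\label{qsize}
Q\leq q_1,q_2\leq20Q .
\end{equation}
We denote its parametrization \eqref{param} by $x_\gamma(u)$.

Each point $x$ belongs to $O(1)$ intervals $J_\gamma$. Indeed, $\gamma$ is
determined by the endpoints of $J_\gamma$. These lie within $Q^{-2}$ of $x$, and
distinct fractions with denominators at most $20Q$ are at least $(20Q)^{-2}$
apart.

Next, a coprime pair $\gamma_1,\gamma_2\in[R,2R]$ can be completed to an element
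of $\Gamma$ with $\gamma_1\leq\gamma_3<2\gamma_1$, and then
$\gamma_2<\gamma_4\leq2\gamma_2$. Therefore
\begin{equation}\label{mass}
\sum_{\gamma\in\Gamma}W(\gamma/R)\gg R^2 .
\end{equation}
Let $\E_\gamma$ denote the average over $\gamma$ with weights proportional to
$W(\gamma/R)$. The data that survive the renormalization of $J_\gamma$ are
$$s_\gamma=(-q_2\vartheta,\,q_1\vartheta)\in\T^2,\qquad
\xi_\gamma=(q_1y,\,q_2y)\in\T^d\times\T^d .$$
We show that $\xi_\gamma$ is nearly uniform and nearly independent of
$s_\gamma$. We need no information about the distribution of $s_\gamma$ itself.

\subsection{Fourier coefficients}
The next lemma is proved in Appendix \ref{App} by Kloosterman's circle method.
Estimates of this type underlie the effective equidistribution theorems for
$SL_2(\R)\ltimes(\R^2)^k$ in \cite{St,SV,SSV}.

\begin{lemma}\label{LmKl}
Let $R,Y\geq2$ and $\Theta\in\R^4$. If $\|k\Theta\|\geq Y^2/R$ for all integers
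$1\leq k\leq Y$, then
$$\sum_{\gamma\in\Gamma}W(\gamma/R)\,e(\gamma\cdot\Theta)\ll R^2Y^{-1/3}.$$
\end{lemma}

\begin{lemma}\label{LmFour}
Let $b\in\Z^2$ and $m=(m_1,m_2)\in\Z^d\times\Z^d$. If $m\neq0$ and
$|b|,|m|\leq Q^\sigma$, then
$$\E_\gamma\,e(b\cdot s_\gamma+m\cdot\xi_\gamma)\ll Q^{-\sigma/3}.$$
\end{lemma}

\begin{proof}
Put $\zeta_1=m_1\cdot y+b_2\vartheta$ and $\zeta_2=m_2\cdot y-b_1\vartheta$. The
phase is
$$q_1\zeta_1+q_2\zeta_2=\gamma\cdot\Theta,\qquad
\Theta=(r_1\zeta_1,\,r_2\zeta_1,\,r_1\zeta_2,\,r_2\zeta_2).$$
By \eqref{mass} it suffices to check the hypothesis of Lemma \ref{LmKl} with
$Y=Q^\sigma$.

Suppose that it fails for some $k\leq Y$, and choose $i$ with $m_i\neq0$. Then
there is $\lambda\in\Z^2+k\zeta_i(-r_2,r_1)$ with $|\lambda|<Y^2/R$. Apply Lemma
\ref{LmRen} to the interval $J$ and its point $x_0$. Since $r_1,r_2\in[r,2r]$, we
get an integer $h$ with
$$|h|\leq\frac{4rY^2}R\leq4Q^{6\sigma},\qquad
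\|hx_0-k\zeta_i\|\leq\frac{Y^2}{Rr}=Q^{2\sigma-1}\leq Q^{-0.8}.$$
Here $hx_0-k\zeta_i=\bh\cdot\alpha(x_0)+b'\vartheta$, where $\bh=(h,-km_i)\neq0$
and $|\bh|,|b'|\leq\lfloor Q^{7\sigma}\rfloor$. As $x_0\in K$, the same distance is
at least $Q^{-7\sigma w}=Q^{-0.7}$. This is a contradiction.
\end{proof}

\subsection{Equidistribution}
For a function $F$ on $\T^2\times\T^{2d}$, let $F^+(s,\xi)$ be the supremum of
$F$ over the ball of radius $Q^{-\kappa}$ about $(s,\xi)$.

\begin{prop}\label{PrEq}
Let $F:\T^2\times\T^{2d}\to[0,1]$ be a Borel function such that
$\int F(s,\xi)\,d\xi\geq\mu$ for every $s$. Then
$$\E_\gamma F^+(s_\gamma,\xi_\gamma)\geq\mu-O(Q^{-\sigma/9}).$$
\end{prop}

\begin{proof}
Take a fixed smooth probability density supported in the unit ball of
$\R^{2n}$, and rescale it to a density $\chi$ supported in the ball of radius
$Q^{-\kappa}$. Then $F^+\geq F*\chi$. Expand $F*\chi$ in a Fourier series with
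frequencies $(b,m)$. At any point $(s,\xi)$, the terms with $m=0$ add up to
$\int(F*\chi)(s,\xi')\,d\xi'\geq\mu$. Next,
$$\sum_{b,m}|\hat\chi(b,m)|\ll Q^{2n\kappa}=Q^{2\sigma/9},$$
and the part of this sum with $|(b,m)|>Q^\sigma$ is $O(Q^{-1})$ by rapid decay.
Since $|\hat F|\leq1$, Lemma \ref{LmFour} shows that the terms with $m\neq0$
contribute $O(Q^{2\sigma/9-\sigma/3})$ to the average.
\end{proof}

\section{Resonances on a random line}\label{SModel}

\subsection{Setting and results}
This section is independent of Sections \ref{SRed} and \ref{SEq}. Let $L$ be a
large integer and let $\cJ$ be a nonempty subset of $\{L,\dots,2L\}$. Suppose
that numbers $\delta_j$, $j\in\cJ$, are given with
\begin{equation}\label{delta}
\delta_j\geq L^{-n-2},\qquad\Sigma:=L^d\sum_{j\in\cJ}\delta_j\leq1 .
\end{equation}
In particular $\delta_j\leq1$ and $\Sigma\geq L^{-3}$. The Cartan times that we
use are indexed by $(j,t)\in\cJ\times\cT$, where
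$$\cT=\Big\{t\in\Z^d:\frac L{200d}\leq t_i\leq\frac L{100d}\text{ for all }i\Big\}.$$
Thus $\#\cT\asymp L^d$. We always write $T=t_1+\dots+t_d$.

Let $s\in[0,1)^2$, $\xi=(\xi_1,\xi_2)\in[0,1)^d\times[0,1)^d$ and $\beta\in\R^d$.
For $l\in\Z^2$ write $l\xi=l_1\xi_1+l_2\xi_2$. Let $U(s,\xi,\beta)$ be the set of
$u\in[1,2]$ for which there are $(j,t)\in\cJ\times\cT$ and
$l\in\Z^2\cap[2^j,2^{j+1}]^2$ such that
\begin{equation}\label{DefU}
|(l_1+s_1)u-(l_2+s_2)|\leq\delta_j2^{T-j},\qquad
\|(l\xi-\beta)_i\|\leq2^{-t_i}\quad(1\leq i\leq d).
\end{equation}

\begin{prop}\label{PrSim}
There is a Borel function $F:[0,1)^{2n}\to[0,1]$ such that
$\mes U(s,\xi,\beta)\geq F(s,\xi)$ for all $s,\xi,\beta$, and
$\int F(s,\xi)\,d\xi\gg\Sigma$ for all $s$.
\end{prop}

The uniformity in $\beta$ matters, since in the application we have no control
over the way $\beta$ depends on $\xi$.

For the dual problem let
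$$\cK_{j,t}=\{(m,k)\in\N\times\N^d:2^{j-T}\leq m<2^{j-T+1},\ 
2^{t_i}\leq k_i<2^{t_i+1}\text{ for all }i\}.$$
These sets are disjoint and $\#\cK_{j,t}=2^j$. Let $U^*(s,\xi)$ be the set of
$u\in[1,2]$ for which there are $(j,t)\in\cJ\times\cT$ and $(m,k)\in\cK_{j,t}$ such
that
\begin{equation}\label{DefU*}
\|k\cdot(\xi_1+u\xi_2)+(m+s_1)u-s_2\|\leq\delta_j2^{-j}.
\end{equation}

\begin{prop}\label{PrDual}
For all $s$ we have $\int\mes U^*(s,\xi)\,d\xi\gg\Sigma$.
\end{prop}

\subsection{Proof of Proposition \ref{PrSim}}
Fix $s$ and put $X=2^{L/10}$. Let $B_j$ be the set of integer points of the
square
$$[2^j,\,2^j+2^{j-3})\times[3\cdot2^{j-1},\,3\cdot2^{j-1}+2^{j-3}).$$
We first remove vectors $l+s$ that are almost proportional. We do this by a
shifted coprimality condition, a device that goes back to Schmidt \cite{Sc} and
is also used in \cite{CT}.

\begin{lemma}\label{LmSep}
There are sets $\Lambda_j\subset B_j$, depending on $s$ in a Borel way, with
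$\#\Lambda_j\geq\frac12\#B_j$ and the following property. If
$l,l'\in\bigcup_j\Lambda_j$ are distinct and $(a,b)\in\Z^2\setminus\{0\}$ satisfies
$|a|,|b|\leq X$, then
\begin{equation}\label{sep}
|a(l+s)+b(l'+s)|\geq2^{-L/2}.
\end{equation}
\end{lemma}

\begin{proof}
Consider the pairs $(A,D)\in\Z^2\times\N$ with $D\leq2X$ and $|Ds-A|<2^{-L/2}$.
Two such pairs satisfy $|DA'-D'A|\leq4X2^{-L/2}<1$, so they all define the same
point $A/D$. Write it with $\gcd(A_1,A_2,D)=1$. If there is no such pair, put
$A=0$ and $D=1$. Let $\Lambda_j$ be the set of $l\in B_j$ for which $Dl+A$ is a
primitive vector.

A prime dividing $D$ cannot divide the vector $Dl+A$. Any other prime $p$
divides it for at most $(2^{j-3}/p+1)^2$ points $l\in B_j$, and only primes
$p\leq D2^{j+1}$ occur. Since $\sum_pp^{-2}<0.46$ and $D\leq2X$, at most half of
$B_j$ is removed when $L$ is large.

Suppose that \eqref{sep} fails. If $a+b=0$, the vector in \eqref{sep} is the
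nonzero integer vector $a(l-l')$, which is impossible. Otherwise
$\pm(-al-bl',a+b)$ is one of the pairs considered above. Hence
$a(Dl+A)+b(Dl'+A)=0$. Proportional primitive vectors with positive coordinates
are equal, so $l=l'$, a contradiction.
\end{proof}

Put $H_{j,t}=\delta_j2^T$. For large $L$ we have
\begin{equation}\label{Hsize}
2L\leq H_{j,t}\leq2^{L/100}.
\end{equation}
For $l\in\Lambda_j$ let $I_{l,t}$ be the interval of length $H_{j,t}4^{-j}$ centered
at $(l_2+s_2)/(l_1+s_1)$. It lies in $[1,2]$, and its points satisfy the first
inequality of \eqref{DefU}. Let $N_{j,t}=\sum_{l\in\Lambda_j}\one_{I_{l,t}}$.

\begin{lemma}\label{LmL2}
$\int_1^2N_{j,t}^2\,du\ll H_{j,t}^2$.
\end{lemma}

\begin{proof}
Let $\omega=2H_{j,t}2^{-j}<\frac12$. If $u\in I_{l,t}\cap I_{l',t}$ with
$l,l'\in\Lambda_j$, then $|(l_1-l_1')u-(l_2-l_2')|\leq\omega$. Therefore
$$N_{j,t}(u)\leq1+2\#\{1\leq k\leq2^j:\|ku\|\leq\omega\}.$$
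Let $k'\leq k$ and $g=\gcd(k,k')$. By Lemma \ref{LmOver} with $z=gu$, the set where
both $\|ku\|\leq\omega$ and $\|k'u\|\leq\omega$ has measure at most
$8\omega^2+2\omega g/k$. The sum of $g/k$ over $k'\leq k$ does not exceed the number
of divisors of $k$. So the integral is $O(1+4^j\omega^2+j2^j\omega)$, which is
$O(H_{j,t}^2)$ by \eqref{Hsize}.
\end{proof}

Fix a nonzero smooth function $\phi:\R\to[0,1]$ supported in $(\frac12,1)$.
Define $\phi_t$ on $\T^d$ by $\phi_t(z)=\prod_i\phi(2^{t_i}z_i)$ for $z\in[0,1)^d$.
The functions $\phi_t$ have disjoint supports, and
\begin{equation}\label{phihat}
\hat\phi_t(0)\asymp2^{-T},\qquad\sum_m|\hat\phi_t(m)|\ll1,\qquad
\sum_{|m|>X}|\hat\phi_t(m)|\ll\frac{2^{L/100}}X .
\end{equation}
The counting function
$$N(u)=\sum_{j,t}\ \sum_{l\in\Lambda_j}\phi_t(l\xi-\beta)\,\one_{I_{l,t}}(u)$$
vanishes outside $U(s,\xi,\beta)$. To compute its moments we expand $\phi_t$ in a
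Fourier series. Suppressing the indices $j,t,j',t'$, put
\begin{align*}
Z_m(\xi)&=\sum_{l\in\Lambda_j}\mes(I_{l,t})\,e(m\cdot l\xi),\\
Z_{m,m'}(\xi)&=\sum_{\substack{l\in\Lambda_j,\ l'\in\Lambda_{j'}\\ l\neq l'}}
\mes(I_{l,t}\cap I_{l',t'})\,e(m\cdot l\xi+m'\cdot l'\xi).
\end{align*}
We have $Z_0\asymp H_{j,t}$. By Lemma \ref{LmL2} and \eqref{Hsize},
\begin{equation}\label{Z00}
|Z_{m,m'}|\leq Z_{0,0}\ll H_{j,t}H_{j',t'}\leq2^{L/50}.
\end{equation}
The contribution of the nonzero frequencies to either moment is bounded by
$$\cE(s,\xi)=\sum_{j,t}\sum_{m\neq0}|\hat\phi_t(m)Z_m|
+\sum_{j,t,j',t'}\ \sum_{(m,m')\neq0}|\hat\phi_t(m)\hat\phi_{t'}(m')Z_{m,m'}|,$$
which does not depend on $\beta$. In $N^2$, the terms with $l=l'$ vanish unless
$t=t'$, so their sum is at most $N$. Since $2^{-T}H_{j,t}=\delta_j$, we find a
number $\mu\asymp\Sigma$ such that for all $\beta$
\begin{equation}\label{moments}
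\Big|\int_1^2N\,du-\mu\Big|\leq\cE,\qquad
\int_1^2N^2du\leq\int_1^2N\,du+O(\Sigma^2)+\cE .
\end{equation}

\begin{lemma}\label{LmErr}
$\int\cE(s,\xi)\,d\xi\ll L^{2n}2^{-0.07L}$.
\end{lemma}

\begin{proof}
For $m\neq0$, distinct $l$ give distinct characters $\xi\mapsto e(m\cdot l\xi)$. So
the $L^2$ norm of $Z_m$ is at most $H_{j,t}2^{-j}\leq2^{-L/2}$.

Now fix $j,t,j',t'$. By \eqref{phihat} and \eqref{Z00}, the terms with $|m|>X$ or
$|m'|>X$ contribute $O(2^{-0.07L})$. Suppose that $|m|,|m'|\leq X$ and
$(m,m')\neq0$. Choose $i$ such that $(a,b)=(m_i,m_i')\neq0$. By symmetry we may
assume $b\neq0$.

Group the pairs $(l,l')$ in $Z_{m,m'}$ according to the character of $\xi$ that
they define. Within one group the vector $v=a(l+s)+b(l'+s)$ is constant, so $l'$
is determined by $l$. By \eqref{sep}, $|v|\geq2^{-L/2}$. For every pair of the
group, $I_{l,t}\cap I_{l',t'}$ is contained in
$$V=\{u\in[1,2]:|v_1u-v_2|\leq\varepsilon\},\qquad
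\varepsilon=2X\,2^{L/100-L}.$$
If $V$ is nonempty, then $|v_2|\leq2|v_1|+\varepsilon$. As $\varepsilon\leq|v|/2$,
this gives $|v_1|\geq|v|/4$. Hence $\mes V\ll\varepsilon/|v|\ll2^{-0.39L}$. By Lemma
\ref{LmL2}, the sum of the coefficients in one group is at most
$$\int_VN_{j,t}\,du\ll(\mes V)^{1/2}H_{j,t}\ll2^{-0.185L}.$$
The sum over all groups is $Z_{0,0}$. By Parseval's identity and \eqref{Z00},
$$\int|Z_{m,m'}|^2d\xi\ll2^{-0.185L}Z_{0,0}\ll2^{-0.16L}.$$
It remains to sum over the frequencies, using \eqref{phihat}, and over the
$O(L^{2n})$ choices of $j,t,j',t'$.
\end{proof}

By Lemma \ref{LmErr}, for large $L$ and every $s$ we have $\cE\leq2^{-L/20}$ on a
set of $\xi$ of measure at least $\frac12$. Recall that $L^{-3}\leq\Sigma\leq1$. On
this set \eqref{moments} gives $\int N\gg\Sigma$ and $\int N^2\ll\Sigma$. By
\eqref{PZ}, $\mes U(s,\xi,\beta)\geq c\Sigma$ for all $\beta$, with a constant
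$0<c\leq1$. We take $F=c\Sigma\,\one_{\{\cE\leq2^{-L/20}\}}$. \qed

\subsection{Proof of Proposition \ref{PrDual}}
If $u$ and $\xi$ are independent and uniform, then $(u,z)$, where
$z=\xi_1+u\xi_2\bmod1$, is uniform on $[1,2]\times\T^d$. For $(m,k)\in\cK_{j,t}$ let
$A_{m,k}$ be the event \eqref{DefU*}, that is,
$$\|k\cdot z+\varphi_m(u)\|\leq\omega_j,\qquad\text{where}\quad
\varphi_m(u)=(m+s_1)u-s_2,\quad\omega_j=\delta_j2^{-j}.$$
It has probability $2\omega_j$. So the number $N$ of events that occur satisfies
$\E N\asymp\Sigma$. By \eqref{PZ} and Fubini's theorem, it suffices to show that
$\E N^2\ll\Sigma$.

Take $(m,k)\in\cK_{j,t}$ and $(m',k')\in\cK_{j',t'}$. If $k$ and $k'$ are not
proportional, then $(k\cdot z,k'\cdot z)$ is uniform on $\T^2$, and the two events
are independent. Otherwise $k=ak^0$ and $k'=bk^0$, with $k^0\in\N^d$ and coprime
$a,b\in\N$. By symmetry we may assume $b\leq a$. For each $u$ we apply Lemma
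\ref{LmOver} to the uniform variable $k^0\cdot z$. The function
$b\varphi_m-a\varphi_{m'}$ is affine in $u$, with slope
$$\rho=bm-am'+(b-a)s_1 .$$
If $|\rho|\geq1$, the cardinality in \eqref{over} has mean at most $4\Omega$ over
$u\in[1,2]$. Then $\mathbb P(A_{m,k}\cap A_{m',k'})\leq16\omega_j\omega_{j'}$. If
$|\rho|<1$, we use the bound $8\omega_j\omega_{j'}+2\omega_j/a$.

All the terms $O(\omega_j\omega_{j'})$ add up to $O(\Sigma^2)$. To sum the terms
$2\omega_j/a$, fix $j,t,a,b$. Since $a$ divides $k_1$, we have
$a\leq2^{t_1+1}\leq2^{j-T}$. There are at most $2^{T+1}/a$ choices of $k$, and $k$
determines $k'$. The condition $|\rho|<1$ leaves at most two values of $bm-am'$.
Each value fixes $m$ modulo $a$, and then $m$ determines $m'$. This gives at most
$4\cdot2^{j-T}/a$ pairs $(m,m')$. The total is
$$\ll\sum_{j,t}\ \sum_{a\geq b\geq1}\frac{2^j}{a^2}\cdot\frac{\omega_j}a
\ll\sum_{j,t}\delta_j\ll\Sigma .$$
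Thus $\E N^2\ll\Sigma^2+\Sigma\ll\Sigma$. \qed

\section{Proof of Theorem \ref{ThCond}}\label{SProof}

\subsection{Choice of the parameters}
For $L\leq j\leq2L$ let
$$\psi_j=\psi\big(2^{M+j+n+7}\big),\qquad
\delta_j=\frac{2^{M+j-n}\psi_j}{\max(1,S_M)},$$
and let $\cJ$ be the set of $j$ with $\delta_j\geq L^{-n-2}$. By \eqref{DefS},
condition \eqref{delta} holds and
\begin{equation}\label{Sigma}
\Sigma\geq\min(1,S_M)-2L^{-2}.
\end{equation}
If $\cJ$ is empty, then $\min(1,S_M)\leq2L^{-2}$ and there is nothing to prove.
For $j\in\cJ$ and large $M$,
\begin{equation}\label{psij}
2^d\delta_j2^{-M-j}\leq\tfrac12\psi_j,\qquad\psi_j\geq Q^{-2},\qquad
2^{M+j+n+7}\leq Q^2 .
\end{equation}

We use the notation of \S\ref{SSSub}. By \eqref{length},
\begin{equation}\label{flat}
|f(x)-y|\leq Q^{-1-\kappa}\qquad\text{for all }x\in J .
\end{equation}
This is the only property of $f$ needed below.

\subsection{Pulling back the resonances}

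\begin{lemma}\label{LmBack}
Suppose that $(s,\xi)\in[0,1)^{2n}$ is within $Q^{-\kappa}$ of
$(s_\gamma,\xi_\gamma)$ modulo $1$.

(a) There is $\beta\in\R^d$ such that $x_\gamma(u)\in E_M$ for all
$u\in U(s,\xi,\beta)$.

(b) We have $x_\gamma(u)\in E_M^*$ for all $u\in U^*(s,\xi)$.
\end{lemma}

\begin{proof}
Choose a lift $(\tilde s,\tilde\xi)\in\R^{2n}$ of $(s_\gamma,\xi_\gamma)$ within
$Q^{-\kappa}\leq2^{-10L}$ of $(s,\xi)$. Replacing $(s,\xi)$ by this lift changes the
left sides of \eqref{DefU} and \eqref{DefU*} by $O(2^{-8L})$, while the right
sides are at least $2^{-3L}$. Write $x=x_\gamma(u)$, and note that
$q_1+uq_2\geq2Q$.

(a) By Lemma \ref{LmRen} with $\zeta=\vartheta$, the number
$q_0=\tilde s_1q_1+\tilde s_2q_2$ is an integer. Put
$$\beta=(\theta_2,\dots,\theta_n)-q_0y .$$
Let $u\in U(s,\xi,\beta)$, and let $j,t,l$ be as in \eqref{DefU}. Apply Lemma
\ref{LmRen} to $\lambda=l+\tilde s$. By \eqref{qsize}, the integer
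$q=q_0+l_1q_1+l_2q_2$ lies in $[Q,2^{M+j+7}]$, and
$$\|qx-\theta_1\|\leq\frac{2\delta_j2^{T-j}}{2Q}=\delta_j2^{T-M-j}.$$
Moreover $qy-(\theta_2,\dots,\theta_n)\equiv l\tilde\xi-\beta$ modulo $\Z^d$, and
$q|f(x)-y|=O(2^{-8L})$ by \eqref{flat}. Hence
$\|qf_i(x)-\theta_{i+1}\|\leq2^{1-t_i}$ for $1\leq i\leq d$. Multiplying, we get
$$\prod_{i=1}^n\|q\alpha_i(x)-\theta_i\|\leq2^d\delta_j2^{-M-j}.$$
Since $\psi(q)\geq\psi_j$, \eqref{psij} shows that $x\in E_M$.

(b) Let $j,t,m,k$ be as in \eqref{DefU*}, and put $\zeta=\vartheta-k\cdot y$. Then
$$\zeta(-q_2,q_1)\equiv(\tilde s_1+k\cdot\tilde\xi_2,\ \tilde s_2-k\cdot\tilde\xi_1)
\pmod{\Z^2}.$$
Take $\lambda_1=m+\tilde s_1+k\cdot\tilde\xi_2$. By \eqref{DefU*} there is
$\lambda_2\equiv\tilde s_2-k\cdot\tilde\xi_1$ modulo $1$ with
$|\lambda_1u-\lambda_2|\leq2\delta_j2^{-j}$. Since $m\geq2^{0.99L}$ and
$|k|\leq2^{1+L/100}$, we have $m/2\leq\lambda_1\leq3m/2$ and $0\leq\lambda_2\leq4m$.
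Lemma \ref{LmRen} and \eqref{qsize} give an integer $h\in[Q,110Qm]$ with
$$\|hx+k\cdot y-\vartheta\|\leq\delta_j2^{-M-j}.$$
Let $\bh=(h,k)$. By \eqref{flat},
$\|\bh\cdot\alpha(x)-\vartheta\|\leq2\delta_j2^{-M-j}$. Also
$mk_1\cdots k_d\leq2^{j+n}$, so $Q\leq\Pi(\bh)\leq2^{M+j+n+7}$. Now \eqref{psij}
shows that $x\in E_M^*$.
\end{proof}

\subsection{End of the proof}
If $E=E_M$, let $F$ be given by Proposition \ref{PrSim}. If $E=E_M^*$, let
$F(s,\xi)=\mes U^*(s,\xi)$ and use Proposition \ref{PrDual}. In both cases we
regard $F$ as a function on the torus, and $\int F(s,\xi)\,d\xi\geq c_1\Sigma$ for
all $s$, with a constant $c_1>0$. By Lemma \ref{LmBack},
$$\mes\{u\in[1,2]:x_\gamma(u)\in E\}\geq F^+(s_\gamma,\xi_\gamma).$$
On $[1,2]$ we have $x_\gamma'\gg Q^{-2}$, and the intervals $J_\gamma$ have bounded
overlap. Using \eqref{mass}, we obtain
$$\mes(E\cap J)\gg Q^{-2}\sum_\gamma W(\gamma/R)F^+(s_\gamma,\xi_\gamma)
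\gg\frac{R^2}{Q^2}\,\E_\gamma F^+(s_\gamma,\xi_\gamma).$$
Here $R^2/Q^2=r^{-2}\geq\mes J$. By Proposition \ref{PrEq} and \eqref{Sigma}, the
last average is at least $c_1\min(1,S_M)-O(M^{-2})$. This proves Theorem
\ref{ThCond}, and with it Theorem \ref{ThGraph}. \qed

\section{Manifolds and rectifiable curves}\label{SMan}

\subsection{Proof of Theorem \ref{ThMan}}
We first check that, for any given $\vartheta\in\R$, almost every point of $\cM$
is Diophantine over $\vartheta$. Let $g$ be a parametrization near a point where
its derivatives span $\R^n$. By \cite[Proposition 3.4]{KM} there are a ball $B$
about this point and constants $C,a>0$ such that every function
$G=c_0+\bh\cdot g$, with $c_0\in\R$ and $\bh\neq0$, satisfies
$$\mes\{x\in B:|G(x)|<\varepsilon\}\leq C\big(\varepsilon/\sup\nolimits_B|G|\big)^a
\qquad\text{for all }\varepsilon>0 .$$
The functions $1,g_1,\dots,g_n$ are linearly independent on $B$. So $\sup_B|G|$ is
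bounded below uniformly in $c_0\in\R$ and $\bh\in\Z^n\setminus\{0\}$. For each $H$,
Definition \ref{DefDio} involves $O(H^{n+2})$ such functions, counting the choice
of the nearest integer. Hence the set of $x\in B$ for which $g(x)$ is not
$w$-Diophantine over $\vartheta$ has measure $O(\sum_{H\geq2}H^{n+2-aw})$. This
tends to $0$ as $w\to\infty$.

Locally, and after a permutation of the coordinates, $\cM$ is the graph of a
$C^1$ map of the first $\dim\cM$ coordinates. Fixing all of these except the
first, we foliate $\cM$ locally by arcs of Lipschitz graphs. By Fubini's theorem,
almost every point of almost every arc is Diophantine over $\theta_1$ and over
$\vartheta$. Apply Theorem \ref{ThGraph} to each such arc, once with the shift
$\theta$ and once with the shift $(\vartheta,0,\dots,0)$. A second application of
Fubini's theorem completes the proof. \qed

\begin{remark}
With zero shifts, Theorem \ref{ThMan} also holds for every affine subspace of
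positive dimension that contains one point $\alpha^0$ which is Diophantine over
$0$. Indeed, each function $p+\bh\cdot\alpha$ with $p\in\Z$ and $0<|\bh|\leq H$ is
affine on the subspace, and has modulus at least $H^{-w_0}$ at $\alpha^0$ for some
fixed $w_0$. In a ball about $\alpha^0$ its modulus is therefore less than $H^{-w}$
only on a set of measure $O(H^{w_0-w})$. The rest of the proof is unchanged.
\end{remark}

\subsection{Proof of Theorem \ref{ThRect}}
Up to a set of zero length, a rectifiable curve is covered by countably many
$C^1$ arcs \cite[3.2.29]{Fe}, and hence by countably many Lipschitz graphs over
coordinate axes. Theorem \ref{ThGraph} takes care of the points that are
Diophantine over $0$.

Let $\alpha$ be any other point. Then for each $w$ the inequality
$\|\bh\cdot\alpha\|<|\bh|^{-w}$ has infinitely many solutions. Since
$\psi(\Pi(\bh))\geq|\bh|^{-n-1}$ for large $|\bh|$, we get $\alpha\in\cD(\psi,0)$.
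By Khintchine's transference principle \cite[Chapter V]{Ca}, for every
$v<1/(n-1)$ there are infinitely many $q$ with $\max_i\|q\alpha_i\|<q^{-v}$. As
$n/(n-1)>1+1/n$, this gives $\alpha\in\cS(\psi,0)$.

For the last assertion of the theorem, take
$\psi(q)^{-1}=q(\ln q)^n(\ln\ln q)(\ln\ln\ln q)$ for large $q$. \qed

\appendix
\section{An exponential sum over $SL_2(\Z)$}\label{App}

\begin{proof}[Proof of Lemma \ref{LmKl}]
Let $|\cdot|_2$ be the Euclidean norm and let $\Delta(z)=z_1z_4-z_2z_3$. We first
treat a Gaussian weight. We claim that for all $\Theta\in\R^4$
\begin{equation}\label{Gauss}
G(\Theta):=\sum_{\gamma\in\Gamma}e^{-\pi|\gamma|_2^2/R^2}e(\gamma\cdot\Theta)
\ll R^2\sum_{1\leq k\leq R}k^{-4/3}\Big(1+\frac{R\|k\Theta\|}k\Big)^{-1}.
\end{equation}
We have $G(\Theta)=\int_\T P(x)e(-x)\,dx$, where
$$P(x)=\sum_{z\in\Z^4}e^{-\pi|z|_2^2/R^2}e\big(x\Delta(z)+z\cdot\Theta\big).$$

Cut $\T$ at the mediants of the Farey sequence of order $\lfloor R\rfloor$, as in
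\cite[Chapter 20]{IK}. The arc about a reduced fraction $a/k$ consists of the
points $a/k+v$ with $-1/(kk')\leq v<1/(kk'')$. Here $k'$ and $k''$ are the integers
in $(\lfloor R\rfloor,\lfloor R\rfloor+k]$ congruent to $\bar a$ and $-\bar a$ modulo
$k$, where $a\bar a\equiv1$. In particular $|v|\leq1/(kR)$. For fixed $k$ and $v$,
the admissible $a$ are those for which $\bar a$ lies in a set of consecutive
residues.

For $c\in\Z^4$, summation over $z_1$ and $z_2$ gives
$$\sum_{z\bmod k}e\Big(\frac{a\Delta(z)+c\cdot z}k\Big)
=k^2e\Big(-\frac{\bar a\Delta(c)}k\Big).$$
Hence, by Poisson summation,
$$P\Big(\frac ak+v\Big)=k^{-2}\sum_{c\in\Z^4}e\Big(-\frac{\bar a\Delta(c)}k\Big)
I\Big(v,\Theta-\frac ck\Big),$$
where $I(v,\omega)=\int_{\R^4}e^{-\pi|z|_2^2/R^2}e(v\Delta(z)+z\cdot\omega)\,dz$. In
suitable orthonormal coordinates $\Delta=\frac12(z_1^2+z_2^2-z_3^2-z_4^2)$. So $I$
is a product of four Gaussian integrals, and
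$$|I(v,\omega)|=\frac{R^4}\rho\exp\Big(-\frac{\pi R^2|\omega|_2^2}\rho\Big),\qquad
\rho=1+v^2R^4 .$$
On our arcs $R^2/(k^2\rho)\geq\frac12$. Writing $B=R\|k\Theta\|/k$, we deduce that
$$\sum_c\Big|I\Big(v,\Theta-\frac ck\Big)\Big|\ll\frac{R^4}\rho e^{-B^2/\rho}
\leq\frac{R^4}{1+B^2+v^2R^4}.$$
The integral of the right side over $v\in\R$ is $\pi R^2(1+B^2)^{-1/2}$.

It remains to sum $e(-(a+\bar a\Delta(c))/k)$ over the admissible $a$. Weil's
bound \cite[Corollary 11.12]{IK} states that for every integer $h$ the complete
sum of $e((a+h\bar a)/k)$ has modulus at most $\tau(k)k^{1/2}$, where $\tau$ is the
divisor function. By completion, our sum is
$O(\tau(k)k^{1/2}\ln 2k)=O(k^{2/3})$. This proves \eqref{Gauss}.

Now let $V(z)=W(z)e^{\pi|z|_2^2}$, a smooth function of compact support. By Fourier
inversion,
$$\sum_{\gamma\in\Gamma}W(\gamma/R)e(\gamma\cdot\Theta)
=\int_{\R^4}\hat V(\omega)\,G(\Theta+\omega/R)\,d\omega .$$
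By \eqref{Gauss}, $G\ll R^2$ everywhere, so the region $|\omega|>Y/2$ contributes
$O(R^2/Y)$. If $|\omega|\leq Y/2$ and $k\leq Y$, then
$\|k(\Theta+\omega/R)\|\geq Y^2/(2R)$. For such $\omega$, the terms of \eqref{Gauss}
with $k\leq Y$ give $O(R^2/Y)$, and those with $k>Y$ give $O(R^2Y^{-1/3})$.
\end{proof}

\end{document}
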